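\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}

\title{Nonunique Tangent Flows and Accumulating Singular Times for the Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\geq 3$, we construct a smooth closed embedded hypersurface in $\R^{n+1}$ and a unit-regular, cyclic Brakke flow starting from it whose tangent flows at the first singular time are not unique. The tangent flows agree at negative times and differ at positive times, where they need not be self-similar. This happens on a set of Hausdorff dimension $n-2$. The same flow has infinitely many singular times, and the topology of its time slices is unbounded.
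\end{abstract}

\section{Introduction}

A basic question about mean curvature flow (MCF) is whether the blowup at a singular point is unique; see White \cite{Wh02}. Let $\cM$ be a Brakke flow in $\R^{n+1}$, and let $\cD_\lambda(X,t)=(\lambda X,\lambda^2t)$ denote parabolic dilation. A {\it tangent flow} to $\cM$ at $(p,T)$ is a limit
\begin{equation}
\cT=\lim_{i\to\infty}\cD_{\lambda_i}\big(\cM-(p,T)\big),\qquad \lambda_i\to\infty .
\end{equation}
It is a Brakke flow defined for all $t\in\R$ \cite{Wh97}. Its negative times describe how the singularity forms, and Huisken's monotonicity formula \cite{Hu} shows that they are given by a self-shrinker. Its positive times describe how the singularity is resolved, and Ilmanen \cite{Il95} proposed self-expanders as the model for them. If the tangent flow at $(p,T)$ is unique, then it is invariant under every $\cD_\lambda$, so it is indeed self-expanding at positive times.

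Our first main theorem shows that both uniqueness and forward self-similarity can fail for flows with smooth closed embedded initial data in Euclidean space. We work with integral Brakke flows which are unit-regular and cyclic mod 2, and call these {\it standard}. This is the usual class of weak solutions. It contains the flows produced by elliptic regularization and their limits, and it excludes triple junctions and the sudden vanishing of smooth pieces.

\begin{thmA}
Let $n\geq 3$. There is a standard Brakke flow $\cM$, starting at a smooth closed embedded hypersurface in $\R^{n+1}$, which first becomes singular at a time $T$ along a round $(n-2)$-sphere. This sphere contains a compact set $Z$ of Hausdorff dimension $n-2$ such that, for every $p\in Z$:
\begin{enumerate}[label=\textbf{A.\arabic*},ref=A.\arabic*]
\item\label{A1} some tangent flow to $\cM$ at $(p,T)$ is not self-similar;
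\item\label{A2} $\cM$ has uncountably many distinct tangent flows at $(p,T)$.
\end{enumerate}
\end{thmA}

The formation of the singularity is well behaved. It is of type I, and at negative times every tangent flow at $(p,T)$ is the multiplicity one flow $\sqrt{-t}\,\Sigma\times\R^{n-2}$, for a fixed asymptotically conical shrinker $\Sigma\subset\R^3$. In particular, Theorem A does not decide whether the {\it negative time} part of a tangent flow is always unique.

The key idea is that a choice of resolution can be made locally along the singular set. The asymptotic cone of $\Sigma$ flows into two different expanders. We show that one of them can be prescribed on one open part of the singular sphere and the other on a disjoint open part, even if the two parts alternate at infinitely many scales. Since the two expanders have different topology, this also answers, for standard Brakke flows, the question of whether smooth closed initial data can produce infinitely many singular times.

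\begin{thmB}
Let $\cM$ be the flow of Theorem A, and let $\cM(t)\subset\R^{n+1}$ be the time $t$ slice of its support. Then
\[
\dim H_1\big(\R^{n+1}\setminus\cM(t);\Z_2\big)\to\infty\qquad\text{as }t\downarrow T .
\]
Consequently, $\cM$ has infinitely many singular times, and they accumulate at $T$.
\end{thmB}

The level set flow of our initial hypersurface fattens, and $\cM$ is one of many continuations past time $T$. We make no claim about outermost flows, generic initial data, or the case $n=2$.

At negative times, uniqueness of multiplicity one tangent flows was proved by Schulze \cite{Sc} for closed shrinkers, by Colding-Minicozzi \cite{CM} for cylinders, and by Chodosh-Schulze \cite{CS} for asymptotically conical shrinkers. The recent preprint \cite{OA} treats all singularities of closed embedded surfaces at the first singular time. At positive times, the known results concern cones with smooth links. Chodosh, Daniels-Holgate and Schulze \cite{CDS} showed that, for $2\leq n\leq 6$, the outermost flows from an isolated conical singularity are smooth for a short time and are modelled on the outermost expanders. Bernstein-Wang \cite{BW} used a relative entropy to show that blowups of flows trapped between two such expanders are again expanders. Bernstein-Chen-Wang \cite{BCW} constructed flows out of cones which are not self-similar, but the blowups of those flows at the vertex are expanders. The cone in Theorem A is singular along $\R^{n-2}$, so these results do not apply to it.

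Regarding Theorem B, Miura \cite{Mi} constructed a mean convex flow with infinitely many singular times, from an initial hypersurface which is singular at one point. Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS} proved that generic surfaces in $\R^3$, and generic mean convex hypersurfaces, develop only finitely many singularities. Diederen \cite{Di} showed that topological complexity can increase at an isolated singularity. To our knowledge, Theorems A and B give the first examples of their kind with smooth closed initial data in Euclidean space.

\paragraph{Outline of the Proofs.}
We start from a shrinker $\Sigma\subset\R^3$ whose asymptotic cone fattens. Such shrinkers were predicted by Angenent-Chopp-Ilmanen \cite{ACI} and constructed by Ilmanen-White \cite{IW} and Ketover \cite{Ke}. The cone has two stable expanders $E_1$ and $E_2$. The first consists of two disjoint sheets, while in the second the sheets are joined.

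Next we glue $\Sigma$, $E_1$ and $E_2$ into closed surfaces and rotate them about an axis in $\R^{n+1}$. A fixed point argument turns these into exact solutions. We obtain one smooth flow which becomes singular along a sphere, and two smooth continuations of it. Closed flows with a prescribed conical singularity were constructed by Lee-Zhao \cite{LZ}, following Stolarski's work on Ricci flow \cite{St}. Chen-Lee-Sun-Zhu \cite{CLSZ} realized the products $\Sigma\times\R^k$ by means of a flow with a forcing term. We use the same device, and give a direct proof because we need the two continuations as well.

The main step is to splice the continuations. Shortly after the singular time, we take the first over one part of the sphere and the second over the rest, and restart the flow. We then let the restarting time tend to $T$. The curvature is of order $(t-T)^{-1/2}$, so errors are amplified at most polynomially in $(t-T)^{-1}$, whereas the influence of a region at a fixed distance is exponentially small. Lemma \ref{lem:barrier} turns this into a barrier, which shows that both choices survive in the limit. Theorems A and B follow by alternating the choices on the gaps of a Cantor set.

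\paragraph{Organization of the Paper.}
In Section \ref{S:cone} we describe the shrinker and the two expanders.

In Section \ref{S:closed} we construct the closed smooth flows modelled on them.

In Section \ref{S:splice} we prove the barrier lemma and the splicing result.

In Section \ref{S:A} we prove Theorem A, and in Section \ref{S:B} we prove Theorem B.

\paragraph{Notation.}
We translate time so that $T=0$. Points of $\R^3$ are written $x$ or $y$, and points of $\R^{n+1}$ are written $X$ or $p$. The second fundamental form is $A$ and the unit normal is $\nu$. Signed distance functions are positive inside. The support $\spt\cM$ of a Brakke flow $(\mu_t)$ is the support of $d\mu_t\,dt$ in spacetime. For a convergent sequence of integral Brakke flows, the supports converge locally in the Hausdorff sense after the initial time, by upper semicontinuity of the Gaussian density. Limits of standard flows are standard \cite{SW,Wh09}.

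\section{A Cone with Two Resolutions}\label{S:cone}

In this section we collect the self-similar solutions which we need. A properly embedded surface $S\subset\R^3$ is {\it asymptotic} to a cone $\cC$ if $\lambda S\to\cC$ smoothly, with multiplicity one, on compact subsets of $\R^3\setminus\{0\}$ as $\lambda\downarrow0$. An expander $E$ is {\it stable} if the operator
\[
L_E=\Delta+\tfrac12\langle y,\nabla(\cdot)\rangle+|A|^2-\tfrac12
\]
is nonpositive on $L^2(E,e^{|y|^2/4})$. We quote two results.

\begin{thm}[\cite{Ke}; see also \cite{IW}]\label{thm:shrinker}
There is a smooth properly embedded shrinker $\Sigma\subset\R^3$ which is symmetric across the plane $\{x_3=0\}$ and has two graphical, asymptotically conical ends, such that the level set flow of its asymptotic cone fattens.
\end{thm}

Thus the cone is $\cC=\partial W$, where $W=\{|x_3|\leq h(x_1,x_2)\}$ and $h$ is homogeneous of degree one and smooth away from the origin. The strong maximum principle, applied to the flow of the upper end, gives $h>0$ away from the origin. Any surface $S$ asymptotic to $\cC$ bounds a unique closed region $\Omega_S$ asymptotic to $W$.

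\begin{thm}[\cite{Il95,CCMS,CDS}]\label{thm:outermost}
Let $W\subset\R^3$ be a closed conical region whose boundary is smooth away from the origin. The inner and outer boundaries of the level set flow of $\partial W$ have the form $\sqrt t\,E^\pm$, where $E^\pm$ are smooth properly embedded stable expanders asymptotic to $\partial W$. They are distinct if the level set flow fattens.
\end{thm}

\begin{lemma}\label{lem:expanders}
There are stable expanders $E_1,E_2$ asymptotic to $\cC$ such that:
\begin{enumerate}[label=(\roman*)]
\item the plane $\{x_3=0\}$ lies in the interior of $\Omega_{E_1}$;
\item for all large $R$, the points $\pm Re_3$ are joined by a path in $\overline{B_R}\setminus\Omega_{E_2}$;
\item $E_1\not\subset E_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Ecker-Huisken \cite{EH}, the Lipschitz graph $\{x_3=h\}$ evolves as $\sqrt t\,E_0$, where $E_0$ is an entire graphical expander asymptotic to it. The strong maximum principle puts $E_0$ strictly above the plane. It is stable, because $\nu_3>0$ and $L_{E_0}\nu_3=-\frac12\nu_3$. Let $E_1$ be the union of $E_0$ and its mirror image. Then (i) holds. Let $E_2$ be one of $E^\pm$ which differs from $E_1$. It inherits the mirror symmetry of $W$.

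Suppose that $E_2$ misses the plane. Its upper half $E'$ is then an expander asymptotic to $\{x_3=h\}$. For any $\epsilon>0$, the flow $\sqrt t\,E'$ lies between the flows $\sqrt t\,E_0\pm\epsilon e_3$ for small $t$, and it does so outside a compact set for all $t\leq1$. By the maximum principle, it lies between them at $t=1$. Hence $E'=E_0$ and $E_2=E_1$, a contradiction.

So $E_2$ meets the plane. By symmetry, its tangent plane at such a point is horizontal or vertical. In the horizontal case, symmetry and embeddedness would force $E_2$ to contain an open piece of the plane, and then the whole plane by analyticity. This is impossible, so $E_2$ crosses the plane, and the plane contains a point $q\notin\Omega_{E_2}$. The component of $\R^3\setminus\Omega_{E_2}$ containing $q$ is unbounded, since there are no closed expanders. It is also symmetric. Therefore it contains both ends of $\R^3\setminus\Omega_{E_2}$, which proves (ii).

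Finally, if $E_1\subset E_2$, then $E_2\setminus E_1$ would be a closed expander. This proves (iii).
\end{proof}

\section{Closed Flows through a Sphere of Conical Singularities}\label{S:closed}

In this section we realize $\Sigma$, $E_1$ and $E_2$ by closed rotationally symmetric flows. Define an embedding $\Phi:B_5\times S^{n-2}\to\R^{n-1}\times\R^2=\R^{n+1}$ by
\[
\Phi(x,\omega)=\big((10+x_1)\omega,\;x_2,\;x_3\big).
\]
We call $\Phi(\{0\}\times S^{n-2})$ the {\it core}. For surfaces $\Gamma_t\subset B_5$, the hypersurfaces $\Phi(\Gamma_t\times S^{n-2})$ move by MCF exactly when $\Gamma_t$ has normal velocity
\begin{equation}\label{eq:forced}
\vec H+b^\perp,\qquad b(x)=-\frac{n-2}{10+x_1}\,e_1 .
\end{equation}

\begin{prop}\label{prop:closed}
There are $t_0,c>0$, a compact surface $\Gamma_0\subset B_5$ which is singular only at the origin, and smooth closed embedded solutions $(\Gamma_t)_{-t_0<t<0}$, $(\Gamma^1_t)_{0<t\leq t_0}$ and $(\Gamma^2_t)_{0<t\leq t_0}$ of \eqref{eq:forced} with the following properties.
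\begin{enumerate}[label=(\roman*)]
\item As $t\to0$, all three converge to $\Gamma_0$ as measures, in Hausdorff distance, and in $C^2$ away from the origin.
\item As $t\to0$, we have $\Gamma_t/\sqrt{-t}\to\Sigma$ and $\Gamma^i_t/\sqrt t\to E_i$ locally in $C^2$. The enclosed regions converge to $\Omega_\Sigma$ and $\Omega_{E_i}$.
\item Each surface at time $t\neq0$ has an embedded tubular neighborhood of radius $2c\sqrt{|t|}$.
\end{enumerate}
\end{prop}

We first set up approximate solutions. Fix a compact surface $N_0\subset B_4$, smooth away from the origin, which bounds a region equal to $W$ in $B_3$. Let $S$ be one of $\Sigma,E_1,E_2$. Let $I=[-t_0,0)$ in the first case and $I=(0,t_0]$ in the others. For small $|t|$, the surface $\sqrt{|t|}\,S$ is a small normal graph over $\cC$ in $B_3\setminus B_1$. Cutting off the graph function gives closed surfaces $N_t$, $t\in I$, which equal $\sqrt{|t|}\,S$ in $B_2$ and $N_0$ outside $B_3$. Away from the origin, this family is smooth up to $t=0$. Below, $t_0$ is small and the constants do not depend on it.

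Put $\rho=(|x|^2+|t|)^{1/2}$. The family $N_t$ has uniformly bounded geometry at scale $\rho$: its curvature and normal speed are $O(\rho^{-1})$, with the corresponding bounds on all derivatives, and it has a tubular neighborhood of radius comparable to $\rho$. Let $\partial_t$ be the derivative along normal trajectories, and set
\[
P=\partial_t-\Delta-|A|^2 .
\]

We use weighted parabolic H\"older norms with a fixed exponent. At each point, take the backward parabolic cylinder whose radius is a small fixed multiple of $\rho$, restrict it to times in $I$, and rescale it to unit size. Let $\|u\|_{k,\beta}$ be the supremum over all points of $\rho^{-\beta}$ times the H\"older norm, on the rescaled cylinder, of $u$ if $k=0$, of $(u,\nabla u)$ if $k=1$, and of $(u,\nabla u,\nabla^2u,\partial_tu)$ if $k=2$.

The operator $L=\Delta-\frac12\langle y,\nabla(\cdot)\rangle+|A|^2+\frac12$ on $L^2(\Sigma,e^{-|y|^2/4})$ has discrete spectrum which is bounded above. Fix $\delta\in(0,1)$ such that $L$ has no eigenvalue in $[-\delta,0)$.

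\begin{lemma}\label{lem:linear}
There is a linear operator $G$ with $PGf=f$ such that
\[
\|Gf\|_{2,1+\delta}\leq C\|f\|_{0,\delta-1},\qquad \|Gf\|_{1,1}\leq\epsilon(t_0)\|f\|_{0,\delta-1},
\]
where $\epsilon(t_0)\to0$ as $t_0\to0$. If $S$ is an expander, then $Gf\to0$ away from the origin as $t\downarrow0$.
\end{lemma}

\begin{proof}
Write $\|f\|=\|f\|_{0,\delta-1}$. On $N_t$ we have $\big|P|x|^\gamma\big|\leq C_\gamma|x|^{\gamma-2}$. Hence the function $w=|x|^{1+\delta}+\kappa t|x|^{\delta-1}$ satisfies
\[
Pw\geq\big(\kappa-C-C\kappa|t||x|^{-2}\big)|x|^{\delta-1}.
\]
Choosing first $\kappa$ and then $R_0$ large, we obtain
\begin{equation}\label{eq:ext}
Pw\geq\rho^{\delta-1}\quad\text{and}\quad \tfrac12|x|^{1+\delta}\leq w\leq2|x|^{1+\delta}\qquad\text{where }|x|\geq R_0\sqrt{|t|}.
\end{equation}
Let $\chi$ be a cutoff function supported in $B_2$ and equal to $1$ on $B_1$.

{\it Step (1): The shrinker.} Let $\Pi$ be the projection onto the eigenfunctions of $L$ with nonnegative eigenvalue. By density, there is a finite dimensional space $\mathcal V\subset C_c^\infty(\Sigma)$ which $\Pi$ maps isomorphically onto the range of $\Pi$. Given $t_1\in(-t_0,0)$ and $\varphi\in\mathcal V$, solve $Pu=f$ on $[-t_0,t_1]$ with initial value $\sqrt{t_0}\,\varphi(x/\sqrt{t_0})$. Set
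\[
v(y,\tau)=e^{\tau/2}(\chi u)(e^{-\tau/2}y,-e^{-\tau}),\qquad \tau_0=-\log t_0\leq\tau\leq\tau_1=-\log|t_1| .
\]
Then $v(\tau_0)=\varphi$ and $\partial_\tau v=Lv+g$, where $g=e^{-\tau/2}P(\chi u)$. The term $e^{-\tau/2}\chi f$ is bounded by $e^{-\delta\tau/2}\|f\|$. The terms involving derivatives of $\chi$ are supported where $|y|\geq e^{\tau/2}$, so their Gaussian $L^2$ norm is at most $Ce^{-\tau}\|u\|_{2,1+\delta}$. Thus
\[
\|g(\tau)\|_{L^2}\leq Cme^{-\delta\tau/2},\qquad m:=\|f\|+\sqrt{t_0}\,\|u\|_{2,1+\delta}<\infty .
\]

Suppose that $\Pi v(\tau_1)=0$. Integrating backward from $\tau_1$ gives $\|\Pi v(\tau)\|_{L^2}\leq Cme^{-\delta\tau/2}$. In particular, $\|\varphi\|_{C^3}\leq Cme^{-\delta\tau_0/2}$. The remaining eigenvalues are less than $-\delta$, so integrating forward from $\tau_0$ gives the same bound for $(1-\Pi)v(\tau)$. Local parabolic estimates now give
\[
|u|\leq Cm\rho^{1+\delta}
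\]
where $|x|\leq R_0\sqrt{-t}$. This bound also holds at the initial time, so by \eqref{eq:ext} and the maximum principle it holds everywhere. Schauder estimates yield $\|u\|_{2,1+\delta}\leq Cm$. For small $t_0$, we conclude that
\begin{equation}\label{eq:apriori}
\|u\|_{2,1+\delta}\leq C\|f\| .
\end{equation}
Taking $f=0$ shows that the linear map $\varphi\mapsto\Pi v(\tau_1)$ is injective, and hence bijective. So for every $f$ there is a unique $\varphi\in\mathcal V$ with $\Pi v(\tau_1)=0$. The resulting solution is linear in $f$ and satisfies \eqref{eq:apriori}.

{\it Step (2): The expanders.} Let $S=E_i$. Conjugation by $e^{|y|^2/8}$ turns $-L_S$ into $-\Delta+|y|^2/16+O(1)$, which has discrete spectrum. Taking the ground state on each component and using stability, we find $\phi>0$ with $L_S\phi\leq0$. Since $\phi\in L^2(e^{|y|^2/4})$, elliptic estimates show that $\phi$ and its derivatives decay faster than any power of $|y|$. In $B_2$, the function $w'=t^{(1+\delta)/2}\phi(x/\sqrt t)$ satisfies
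\[
Pw'=t^{(\delta-1)/2}\big(\tfrac\delta2\phi-L_S\phi\big)\geq\tfrac\delta2\,t^{(\delta-1)/2}\phi .
\]
Let $\zeta=\zeta(|x|/\sqrt t)$ be a cutoff which vanishes for $|x|\leq R_0\sqrt t$ and equals $1$ for $|x|\geq2R_0\sqrt t$. In the region $|x|\leq2R_0\sqrt t$ we have $P(\zeta w)\geq-Ct^{(\delta-1)/2}$. The error caused by multiplying $w'$ by $\chi$ lies in $|x|\geq1$ and tends to zero with $t$. Hence, for a large constant $\kappa'$ and small $t_0$, the function $\bar w=\zeta w+\kappa'\chi w'$ satisfies
\[
P\bar w\geq\tfrac12\rho^{\delta-1},\qquad 0\leq\bar w\leq C\rho^{1+\delta}.
\]
Given $t_1\in(0,t_0)$, solve $Pu=f$ on $[t_1,t_0]$ with zero initial value. The maximum principle gives $|u|\leq2\|f\|\bar w$, and Schauder estimates give \eqref{eq:apriori}.

{\it Step (3): The limit.} In both cases, let $t_1\to0$ and apply the Arzel\`a-Ascoli theorem. Taking the limit along a fixed ultrafilter makes it linear in $f$. This defines $u=Gf$, and \eqref{eq:apriori} still holds. In particular, $|\partial_tu|\leq C\|f\|\rho^{\delta-1}$, which proves the last assertion of the lemma.

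Normal trajectories move a distance at most $C\sqrt{t_0}$, and the initial value of $u$ vanishes for $|x|\geq C\sqrt{t_0}$. Integrating $\partial_tu$ along trajectories where $\rho\geq C\sqrt{t_0}$, and using \eqref{eq:apriori} elsewhere, we obtain
\[
|u|\leq C\|f\|\min(\rho^2,t_0)\,\rho^{\delta-1}\leq Ct_0^{\delta/2}\|f\|\,\rho .
\]
Interpolating between this bound and $\|u\|_{2,1}\leq C\|f\|$ gives the estimate for $\|u\|_{1,1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:closed}]
If $\|u\|_{1,1}$ is small, the normal graph of $u$ over $N_t$ solves \eqref{eq:forced} exactly when
\[
Pu=\mathcal E+Q(u).
\]
Here $\mathcal E$ is $\langle\vec H+b,\nu\rangle$ minus the normal speed of $N_t$. It equals $\langle b,\nu\rangle$ in $B_2$, so $\|\mathcal E\|_{0,\delta-1}\leq C$. The remainder has the form
\[
Q(u)=a_1(u/\rho,\nabla u)*\nabla^2u+\rho^{-1}a_2(u/\rho,\nabla u)+a_3(u,\nabla u).
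\]
The $a_j$ are smooth, with uniformly bounded dependence on $(x,t)$ at scale $\rho$. The functions $a_1$ and $a_3$ vanish at zero, and $a_2$ vanishes there to second order. Therefore $Q(0)=0$ and
\begin{equation}\label{eq:Q}
\begin{split}
\|Q(u)-Q(v)\|_{0,\delta-1}\leq{}&C\big(1+\|u\|_{2,1+\delta}+\|v\|_{2,1+\delta}\big)\|u-v\|_{1,1}\\
&+C\|v\|_{1,1}\|u-v\|_{2,1+\delta}.
\end{split}
\end{equation}

First let $S=\Sigma$. By Lemma \ref{lem:linear} and \eqref{eq:Q}, for small $t_0$ the map $f\mapsto\mathcal E+Q(Gf)$ is a contraction of the closed unit ball about $\mathcal E$ in the norm $\|\cdot\|_{0,\delta-1}$. Let $f$ be its fixed point, and let $\Gamma_t$ be the graph of $u=Gf$. Away from the origin, $u$ extends to time $0$. Call its value there $u_0$, and let $\Gamma_0$ be the closure of the graph of $u_0$ over $N_0$.

Now let $S=E_i$. Transport $u_0$ along the normal trajectories of $N_t$ and multiply it by $\zeta$; this is well defined when $R_0$ is large. The resulting function $\bar u$ satisfies $\|\bar u\|_{2,1+\delta}\leq C$ and $\|\bar u\|_{1,1}\leq C\epsilon(t_0)$. As before, for small $t_0$ the map
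\[
f\mapsto\mathcal E-P\bar u+Q(\bar u+Gf)
\]
is a contraction of the closed unit ball about $\mathcal E-P\bar u$. Let $\Gamma^i_t$ be the graph of $u=\bar u+Gf$, where $f$ is the fixed point. Then $u\to u_0$ away from the origin as $t\downarrow0$.

In all three cases, $\|u\|_{1,1}$ is small and $\|u\|_{2,1+\delta}\leq C$. So the graphs are embedded and inherit (i)--(iii) from $N_t$; in (ii) we use $\delta>0$. They are smooth by parabolic regularity.
\end{proof}

We write $M_t$ (for $t\leq0$) and $M_t^i$ (for $t>0$) for the rotated hypersurfaces, and $K_t$ and $K_t^i$ for the compact regions which they bound. Let $d_i(\cdot,t)$ be the signed distance to $M^i_t$. By (ii),
\begin{equation}\label{eq:distconv}
t^{-1/2}\,d_i\big(\Phi(\sqrt t\,y,\omega),t\big)\longrightarrow\text{ the signed distance from $y$ to $E_i$}
\end{equation}
as $t\downarrow0$, uniformly in $\omega$ and locally uniformly in $y$. We may assume that $c\leq\frac12$ and $t_0\leq1$.

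\section{Splicing Two Flows}\label{S:splice}

In this section we show that the flows $M^1_t$ and $M^2_t$ can be prescribed on different parts of the core. The following lemma says that a level set flow which agrees with $M^i_s$ in a ball stays exponentially close to $M^i_t$ in a smaller ball. The important point is that the conclusion does not depend on the starting time $s$. Set $\eta_s=\sqrt s\,e^{-1/\sqrt s}$.

\begin{lemma}\label{lem:barrier}
There is a constant $\Lambda$ with the following property. Let $d$ be one of $\pm d_1,\pm d_2$, and let $0<s<t_0$, $0<r\leq1$ and $p\in\R^{n+1}$. Let $F$ be a continuous viscosity solution of the level set equation for $t\geq s$. Suppose that $F(X,s)>0$ whenever $|X-p|<r-\eta_s$ and $d(X,s)>\eta_s$. Then $F(X,t)>0$ whenever $s\leq t\leq t_0$, $|X-p|<r/2$, and
\begin{equation}\label{eq:depth}
\min\Big\{\frac{d(X,t)}{\sqrt t},\,\frac c2\Big\}>\exp\Big(\Lambda-\frac{r}{2\sqrt t}\Big).
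\end{equation}
\end{lemma}

\begin{proof}
Choose a smooth odd nondecreasing function $\psi$ such that $\psi(a)=a$ on $[0,c/2]$, $\psi(a)\leq a$ for $a\geq0$, and $\psi$ is constant on $[c,\infty)$. For $\Lambda\geq2$, define
\[
D=\sqrt t\,\psi\Big(\frac d{\sqrt t}\Big),\qquad q=\frac{r^2-|X-p|^2}{r\sqrt t},\qquad \ell=\sqrt t\,e^{\Lambda-q},\qquad v=D-\ell .
\]
By Proposition \ref{prop:closed}(iii), $v$ is smooth. It is positive at the points described in the conclusion. So it suffices to show that $v<0$ on the closed set $\{F\leq0\}$.

Wherever $v\geq0$, we have $\ell\leq D\leq\sqrt t$ and thus $q\geq\Lambda$. At such points,
\[
r-|X-p|\geq\tfrac12\Lambda\sqrt t>\eta_t\qquad\text{and}\qquad d\geq D\geq\ell>\eta_t .
\]
By hypothesis, then, $v<0$ on $\{F\leq0\}$ at time $s$. Suppose that this fails later. Since $\{v\geq0\}$ is compact, there is a first time at which $v$ vanishes at a point of $\{F\leq0\}$. The indicator function of $\{F\leq0\}$ is a viscosity subsolution of the level set equation \cite{BSS}. Testing it with $-v$, we find that at this point
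\begin{equation}\label{eq:visc}
\partial_tv-\Delta v+\nabla^2v(\xi,\xi)\geq0
\end{equation}
for some vector $\xi$ with $|\xi|\leq1$, where $\xi=\nabla v/|\nabla v|$ if $\nabla v\neq0$. All derivatives in this proof are Euclidean.

We now estimate the terms of \eqref{eq:visc}, with constants depending only on $n$ and $c$. Since $q\geq\Lambda$ and $r\geq\sqrt t$,
\[
\partial_t\ell=\frac{1+q}{2t}\,\ell\geq\frac{\Lambda\ell}{2t},\qquad|\nabla\ell|\leq\frac{2\ell}{\sqrt t},\qquad|\nabla^2\ell|\leq\frac{C\ell}t .
\]
We claim that
\begin{equation}\label{eq:D}
\partial_tD-\Delta D+\nabla^2D(\xi,\xi)\leq C\ell/t .
\end{equation}

{\it Case (1): $d<c\sqrt t/2$.} Then $D=d$ nearby, and $d=\ell$ at the point. Let $k_j$ be the principal curvatures at the nearest point of $M^i_t$, so that $|k_j|\leq(2c\sqrt t)^{-1}$. Because $M^i_t$ moves by MCF,
\[
\partial_td-\Delta d=\sum_j\frac{k_j^2\,d}{1-k_jd}\leq\frac{C\ell}t .
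\]
Moreover $|\nabla\ell|\leq c\leq\frac12$, so $|\nabla v|\geq\frac12$. Since $\nabla^2d(\nabla d,\cdot)=0$, we get
\[
|\nabla^2d(\xi,\xi)|\leq4|\nabla^2d|\,|\nabla\ell|^2\leq C\ell^2t^{-3/2}\leq C\ell/t .
\]

{\it Case (2): $d\geq c\sqrt t/2$.} Then $\ell=D\geq c\sqrt t/2$, and so
\[
|\partial_tD|+|\nabla^2D|\leq Ct^{-1/2}\leq C\ell/t .
\]

This proves \eqref{eq:D}. The left side of \eqref{eq:visc} is therefore at most $(C-\Lambda/2)\ell/t$. This is negative when $\Lambda$ is large, a contradiction.
\end{proof}

Fix $\omega_0\in S^{n-2}$ and put $z(\omega)=10\dist(\omega,\omega_0)-1$. Then $z$ is an arclength parameter along the meridians of the core, and the band $0\leq z\leq1$ avoids the poles. For $U\subset(0,1)$, define the sector
\[
\cS(U)=\Phi\big(B_5\times z^{-1}(U)\big).
\]

\begin{prop}\label{prop:splice}
Let $U_1,U_2\subset(0,1)$ be disjoint open sets. There is a standard Brakke flow $\cM$ which equals $M_t$ for $-t_0/2\leq t\leq0$, and there are disjoint open sets $\cI,\cO\subset\R^{n+1}\times(0,\infty)$, both disjoint from $\spt\cM$, such that the following hold.
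\begin{enumerate}[label=(\alph*)]
\item A compact connected subset of $\R^{n+1}\times\{t\}$ which meets both $\cI$ and $\cO$ also meets $\spt\cM$.
\item If $\dist(X,M_0)>\sqrt{2nt}$, then $(X,t)\in\cI$ when $X\in K_0$, and $(X,t)\in\cO$ otherwise.
\item Suppose that $\overline{B_r(p)}\subset\cS(U_i)$, $r\leq1$, $|X-p|<r/2$ and $0<t<t_0$. If \eqref{eq:depth} holds for $d=d_i$, then $(X,t)\in\cI$. If it holds for $d=-d_i$, then $(X,t)\in\cO$.
\end{enumerate}
\end{prop}

\begin{proof}
{\it Step (1): Restarting at time $s$.} Let $J_s\subset U_1$ be finite unions of closed intervals whose interiors increase to $U_1$ as $s\downarrow0$. Define
\[
\widetilde K^s=\big(K^1_s\cap\cS(J_s)\big)\cup\big(K^2_s\setminus\cS(J_s)\big).
\]
By rotational symmetry, the parts of $\partial\widetilde K^s$ coming from $M^1_s$ and $M^2_s$ have total area equal to a convex combination of $|M^1_s|$ and $|M^2_s|$. This tends to $|M_0|$. Each endpoint of $J_s$ contributes an additional wall of area at most $C|K^1_s\triangle K^2_s|$, which tends to zero. We let the number of intervals grow so slowly that the total area of the walls tends to zero.

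Let $f^s$ be a mollification of the indicator function of $\widetilde K^s$ at scale $\eta_s$. For almost every $a\in(0,1)$, the set $\{f^s>a\}$ has smooth boundary whose level set flow does not fatten. By the coarea formula, we can choose such an $a$ so that the perimeter of this set is at most that of $\widetilde K^s$. These sets converge to $K_0$ in $L^1$. By lower semicontinuity and the perimeter bound, their perimeter measures converge to the area measure of $M_0$.

Let $F^s$ solve the level set equation with $F^s(\cdot,s)=f^s-a$. Elliptic regularization \cite[\S\S10--11]{Il94} gives a standard Brakke flow $\cM^s$ which starts from $\{f^s=a\}$ at time $s$, is supported in $\{F^s=0\}$, and at almost every time is the perimeter measure of $\{F^s(\cdot,t)>0\}$.

{\it Step (2): The limit.} Along a sequence $s\downarrow0$, the flows $\cM^s$ converge to a standard flow for $t>0$. Their initial measures converge to the area measure of $M_0$, so Brakke's inequality holds in the limit starting from time $0$. Joining this limit to $(M_t)_{t\leq0}$ gives a cyclic integral Brakke flow $\cM$.

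Let $\cI$ be the set of points having a neighborhood on which $F^s>0$ for all small $s$ in the sequence. Define $\cO$ in the same way with $F^s<0$. These sets are open, disjoint, and disjoint from $\spt\cM$.

To prove (a), suppose that the given set misses $\spt\cM$. Then it has a neighborhood $V\times(t-\epsilon,t+\epsilon)$, with $V$ open and connected, which misses $\spt\cM^s$ for small $s$. For such $s$ and all $t'$ near $t$, the function $F^s(\cdot,t')$ takes both signs in $V$. So $\{F^s(\cdot,t')>0\}$ has positive perimeter in $V$, a contradiction.

Any closed ball disjoint from $M_0$ lies, for small $s$, on the corresponding side of $\{f^s=a\}$. Comparison with shrinking spheres then gives (b).

In the setting of (c), we have $\widetilde K^s\cap B_r(p)=K^i_s\cap B_r(p)$ for small $s$. Hence Lemma \ref{lem:barrier} applies to $(F^s,d_i)$ and to $(-F^s,-d_i)$. Since \eqref{eq:depth} is an open condition which does not involve $s$, this proves (c).

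{\it Step (3): Unit regularity at time zero.} Points of the core have Gaussian density greater than one, since $\Sigma$ is not flat. At any other point of $M_0$, each tangent flow is a multiplicity one plane at negative times. By (a) and (b), it does not vanish at any positive time, so it is the static plane. Brakke's regularity theorem \cite{Br,KT,To} shows that $\cM$ is smooth in a spacetime neighborhood of the point. Thus $\cM$ is standard.
\end{proof}

\section{Nonuniqueness of Tangent Flows}\label{S:A}

In this section we choose $U_1$ and $U_2$ and prove Theorem A. For $k\geq1$, put $r_k=10^{-2^k}$. Let $Z_0\subset[0,1]$ be the compact set of numbers having a decimal expansion with digit $0$ in all the places $2,4,8,\dots$. Let $\mathcal Q_k$ be the set of truncations of these expansions after $2^k-1$ digits, and set
\[
U_1=\bigcup_{k\geq1}\,\bigcup_{q\in\mathcal Q_k}(q+r_k,\;q+5r_k),\qquad
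U_2=\bigcup_{k\geq1}\,\bigcup_{q\in\mathcal Q_k}(q+5r_k,\;q+10r_k).
\]

\begin{lemma}\label{lem:cantor}
The sets $U_1$ and $U_2$ are disjoint, and $Z_0$ has Hausdorff dimension one. For every $z_0\in Z_0$ and $k\geq1$,
\[
(z_0+r_k,\;z_0+3r_k)\subset U_1,\qquad(z_0+5r_k,\;z_0+7r_k)\subset U_2 .
\]
\end{lemma}

\begin{proof}
Distinct elements of $\mathcal Q_k$ differ by at least $10r_k$. The set $Z_0$, and all intervals from stages later than $k$, lie in $\bigcup_{q\in\mathcal Q_k}[q,q+r_k]$. This gives the disjointness and the inclusions.

Choose the free digits independently and uniformly. The resulting probability measure on $Z_0$ gives mass at most $C\,10^{-m+\log_2m}$ to any interval of length $10^{-m}$. By the mass distribution principle, $Z_0$ has dimension one.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $\cM$ be the flow which Proposition \ref{prop:splice} associates to these sets. It starts at the smooth closed embedded hypersurface $M_{-t_0/2}$, and it first becomes singular at time $0$, exactly along the core. Let $Z$ be the set of points of the core with $z\in Z_0$. It has Hausdorff dimension $1+(n-3)=n-2$.

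Fix $p\in Z$, with coordinate $z_0$. After passing to a subsequence, $\cD_{1/r_k}(\cM-(p,0))$ converges to a tangent flow $\cT$. Use the derivative of $\Phi$ at $p$ to identify $\R^{n+1}$ isometrically with $\R^3\times\R^{n-2}$, and let $e\in\R^{n-2}$ be the unit vector in the direction of increasing $z$. On the meridian through $p$, let $\omega_k^1$ and $\omega_k^2$ be the points with $z=z_0+2r_k$ and $z=z_0+6r_k$. By Lemma \ref{lem:cantor}, the closed ball of radius $r_k/2$ about $\Phi(0,\omega^i_k)$ lies in $\cS(U_i)$. We will apply Proposition \ref{prop:splice}(c) to these two balls.

By Lemma \ref{lem:expanders}(iii), there is a segment $\sigma\subset\R^3$, disjoint from $E_2$, whose endpoints lie on opposite sides of $E_1$. Choose $\alpha\in(0,c/2)$ so that $\dist(\sigma,E_2)>2\alpha$ and both endpoints are at distance more than $2\alpha$ from $E_1$. Then fix $\theta>0$ so small that
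\[
3\theta\sigma\subset B_{1/8}\qquad\text{and}\qquad e^{\Lambda-1/(12\theta)}<\alpha .
\]

Consider first the time $t=\theta^2r_k^2$. By \eqref{eq:distconv} and (c), for large $k$ the segment $\Phi(\theta r_k\sigma,\omega_k^1)\times\{t\}$ has one endpoint in $\cI$ and the other in $\cO$. By (a), it meets $\spt\cM$. Passing to the limit, we find $y\in\sigma$ such that
\begin{equation}\label{eq:in}
(\theta y,\;2e,\;\theta^2)\in\spt\cT .
\end{equation}

Consider next the time $t=9\theta^2r_k^2$. By \eqref{eq:distconv} and (c), for large $k$ the point $(\Phi(3\theta r_ky,\omega_k^2),t)$ lies in $\cI\cup\cO$. All the inequalities used are strict, so the same holds on a parabolic neighborhood whose radius is a fixed multiple of $r_k$. Hence
\begin{equation}\label{eq:out}
(3\theta y,\;6e,\;9\theta^2)\notin\spt\cT .
\end{equation}

The dilation $\cD_3$ carries the point in \eqref{eq:in} to the point in \eqref{eq:out}. Therefore $\cD_3\cT\neq\cT$, which proves \ref{A1}.

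Every $\cD_\lambda\cT$ is again a tangent flow at $(p,0)$. The path $\lambda\mapsto\cD_\lambda\cT$ is continuous in the weak topology of measures on spacetime, and it is not constant. So its image is uncountable, which proves \ref{A2}.
\end{proof}

\section{Accumulation of Singular Times}\label{S:B}

In this section we prove Theorem B. Over $U_2$ there is a passage through the enclosed region, and over $U_1$ this passage is blocked. At small times many passages are visible, and we distinguish them by linking numbers.

\begin{proof}[Proof of Theorem B]
Put $a_k=2r_k$ and $b_k=6r_k$. By Lemma \ref{lem:cantor} with $z_0=0$, we have $a_k\in U_1$ and $b_k\in U_2$. Moreover $a_k<b_k<a_{k-1}$ for $k\geq2$, and $a_1<b_1$.

Let $\Delta_R$ be the closed disk of radius $R$ in the plane $\{x_3=0\}$. Fix $R$ so large that Lemma \ref{lem:expanders}(ii) gives a path $\beta\subset\overline{B_R}\setminus\Omega_{E_2}$ from $-Re_3$ to $Re_3$, and so that $\partial\Delta_R$ and $\pm Re_3$ are at distance more than $2\sqrt{2n}$ from $\cC$.

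Fix an integer $m\geq2$ and a meridian $\omega(z)$. For $2\leq k\leq m$, define the $n$-dimensional chain
\[
Y_k=\Phi\big(\sqrt t\,\Delta_R\times\{a_k\leq z\leq a_{k-1}\}\big).
\]
Let $\gamma_k$ be the loop formed by the two paths $\Phi(\sqrt t\,\beta,\omega(b_k))$ and $\Phi(\sqrt t\,\beta,\omega(b_1))$, together with the two arcs $\Phi(\pm\sqrt t\,Re_3,\omega(z))$, $b_k\leq z\leq b_1$.

We claim that $\partial Y_k\times\{t\}\subset\cI$ and $\gamma_k\times\{t\}\subset\cO$ for all sufficiently small $t>0$. For the faces of $\partial Y_k$ at $z=a_k$ and $z=a_{k-1}$, and for the two copies of $\beta$, this follows from Lemma \ref{lem:expanders}, \eqref{eq:distconv} and Proposition \ref{prop:splice}(c). Indeed, we may use balls of a radius depending only on $m$, and the right side of \eqref{eq:depth} then tends to zero with $t$. For the remaining parts, it follows from Proposition \ref{prop:splice}(b), because the bound $|u_0|\leq C|x|^{1+\delta}$ gives $\Gamma_0/\sqrt t\to\cC$.

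Since $\beta$ runs from $-Re_3$ to $Re_3$ inside $\overline{B_R}$, its mod 2 intersection number with $\Delta_R$ is one. The interval $[a_l,a_{l-1}]$ contains $b_k$ only for $k=l$, and the two arcs of $\gamma_k$ avoid $\{x_3=0\}$. So the mod 2 linking number of $\gamma_k$ with $\partial Y_l$ is $\delta_{kl}$ for $2\leq k,l\leq m$. Consequently, $\gamma_2,\dots,\gamma_m$ are linearly independent in
\[
H_1\Big(\R^{n+1}\setminus\bigcup_{l=2}^m\partial Y_l;\;\Z_2\Big).
\]

The loops share a path, so they lie in one component $V$ of $\R^{n+1}\setminus\cM(t)$. By Proposition \ref{prop:splice}(a), $V$ is disjoint from every $\partial Y_l$. Hence the loops are also independent in $H_1(V;\Z_2)$, and
\[
\dim H_1\big(\R^{n+1}\setminus\cM(t);\Z_2\big)\geq m-1
\]
for all sufficiently small $t>0$. Since $m$ is arbitrary, this proves the first assertion.

Suppose that $\cM$ had no singular time in some interval $(0,\epsilon)$. Its slices in this interval would be smooth closed embedded hypersurfaces, all ambient isotopic to one another. Their complements would then have the same finite first Betti number, contradicting the first assertion. Thus the singular times accumulate at $0$.
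\end{proof}

\end{document}
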